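\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{defin}{Definition}[section]
\newtheorem{theorem}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{conj}[defin]{Conjecture}
\newtheorem{remark}[defin]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\cN{\mathcal{N}}
\def\cD{\mathcal{D}}
\def\cA{\mathcal{A}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\vp{\varphi}

\begin{document}

\title[Blow-up for the real defocusing wave equation]{Large exponents and finite time blow-up for the real-valued defocusing wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider real-valued solutions of the defocusing wave equation
$$
u_{tt}-\Delta u+|u|^{p-1}u=0\quad\text{in }\R\times\R^d.
$$
We prove that, if $d\geq 8$ and $p$ is large enough, there are smooth and compactly supported data whose solution blows up in finite time. The proof rests on the asymptotic behavior of the equation as $p$ tends to infinity. The nonlinear term concentrates on the set where $|u|$ touches the level $1$, and we exhibit a free wave for which this concentrated source emits a copy of the same wave, $p$ times smaller in space and time. The repetition of this event produces a singularity with the self-similar rate, which is stable within a symmetry class.
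\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{s1}

A long-standing question in the theory of nonlinear waves is whether smooth data always give rise to global smooth solutions of the problem
\begin{equation}\label{nlw}
\begin{cases}
u_{tt}-\Delta u+|u|^{p-1}u=0 & \mbox{for $t>0$, $x\in\R^d$,}\\
u(0)=u_0,\quad u_t(0)=u_1 & \mbox{in $\R^d$.}
\end{cases}
\end{equation}
Here $d\geq3$, $p>1$ and $u$ is a real scalar function. The equation is {\sl defocusing}: its conserved energy
$$
\int_{\R^d}\frac{u_t^2+|\nabla u|^2}{2}+\frac{|u|^{p+1}}{p+1}
$$
is a sum of nonnegative terms.

For $d=3$ global regularity is proved by J\"orgens \cite{J} if $p<5$, and by Struwe \cite{St} (radial data) and Grillakis \cite{G} if $p=5$. In every dimension, global well-posedness in the energy space holds for $p\leq\frac{d+2}{d-2}$, see \cite{GV,SS}.

If $p>\frac{d+2}{d-2}$ the equation is {\sl supercritical}, and the energy gives no control at small scales. In several ranges of $d$ and $p$, solutions are known to be global under the a priori assumption that the critical Sobolev norm stays bounded, see \cite{KM,KV,Bu}. Some large global solutions are built in \cite{KS}, and loss of Sobolev regularity for rough data is proved by Lebeau \cite{Le}.

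Singularities from smooth data have been found when the unknown has more than one component. Tao \cite{T2} obtains them for a system in dimension three with a specially designed positive potential. Following the work of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} on the Schr\"odinger equation, Shao, Wei and Zhang \cite{SWZ} prove blow-up for {\sl complex-valued} solutions of \eqref{nlw}, for odd integers $p\geq29$ if $d=4$ and $p\geq17$ if $d\geq5$. Buckmaster and Chen \cite{BC} reach $d=4$, $p=7$, again for complex-valued solutions. These constructions write $u$ in terms of a modulus and a rapidly rotating phase, which approximately solve the equations of an imploding fluid. A real solution has no such phase. To our knowledge, no real-valued solution of \eqref{nlw} with smooth data was known to blow up, for any $d$ and $p$.

\medskip
In this paper we prove that such solutions exist if $d\geq8$ and $p$ is large.

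\medskip
We take our starting point from the work of Durastanti \cite{D} on the singular equation $-\Delta u=f/u^\gamma$, where a borderline problem is reached by sending the exponent to infinity. In that limit the solution settles at the level $1$ on $\{f>0\}$, and two-sided bounds are obtained for the logarithm of the large power rather than for $u$. If $\{f>0\}$ is compactly contained in the domain, the nonlinear term becomes a measure carried by the boundary of this set, and the limit equation is linear. We apply this point of view to \eqref{nlw}, although we need none of the theorems of \cite{D}. For the wave equation in one space dimension, where there is no blow-up, the limit $p\to\infty$ was studied earlier by Tao \cite{T1}. He shows that the solutions converge to a wave confined between $-1$ and $1$.

The following formal computation shows what is different in high dimension. Let $h=e^tg(x)$ with $\Delta g=g$, so that $h$ is a free wave, and suppose that $\max e^{-|x|}|g|=1$. Then $|h|\leq1$ in the cone $\{t+|x|\leq0\}$. For odd $p$ the first nonlinear correction to $h$ is
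$$
-e^{pt}(p^2-\Delta)^{-1}g^p .
$$
At distance $O(1/p)$ from the origin it is close to a positive multiple of
$$
-p^{\frac{d-3}{2}}\,e^{pt}\int_{\R^d}|x'|^{-\frac{d-1}{2}}\,e^{p\,x\cdot x'/|x'|}\,\big(e^{-|x'|}g(x')\big)^p\,dx' .
$$
The last factor concentrates on the set where $e^{-|x|}|g|=1$. Its mass is small, but it is multiplied by $p^{\frac{d-3}{2}}$, which accounts for the focusing at the vertex of the cone. In $\R^8$ we choose $g$ so that the contact set consists of two $3$-spheres, carrying opposite signs. The mass is then of order $p^{-5/2}$, and the correction turns out to be $-h(pt,px)$ up to a positive factor of order one. The scaling of the equation allows us to start again from this smaller copy, and the amplitude is multiplied by about $p^{\frac2{p-1}}$ at each step. A radial $g$ would not work, because its contact set is the origin.

A cascade of focusing waves was used by Tao \cite{T3} to produce blow-up in dimension $d\geq11$, for a system whose nonlinearity is built for that purpose. Here the cascade is driven by the pure power itself. Our symmetry class is the one of the saddle-shaped solutions of elliptic equations, see \cite{CT}.

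\medskip
The paper is organized as follows. Section \ref{s2} contains the definitions and the results. In Section \ref{s3} we estimate the $p$-th power of a perturbation of $h$ from above and from below. In Section \ref{s4} we construct the wave emitted by the contact set and find its limit as $p$ tends to infinity. In Section \ref{s5} we show that the solution reproduces its own data at the next scale, and in Section \ref{s6} we prove the theorems. Section \ref{s7} lists the questions that we leave open.

\subsection*{Notations}

We set $f(s)=|s|^{p-1}s$ and $\Box=\partial_t^2-\Delta$. A {\sl free wave} is a solution of $\Box v=0$. We write $B_r$ for the ball of radius $r$ centered at the origin, $e_1$ for the first coordinate vector, and $K_T=\{(t,x):t+|x|\leq T\}$. The symbols $\nabla$ and $\partial^\alpha$ refer to space derivatives.

Points of $\R^8$ are written $x=(y,z)$ with $y,z\in\R^4$. For a function $G$ we put $G^*(t,y,z)=G(t,z,y)$, and we use the same symbol for the image of a set under this exchange. We will use the scaled derivatives
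$$
D=\big(p^{-1}\nabla_y,\;p^{-1/2}\nabla_z\big).
$$
In Sections \ref{s3} and \ref{s4} the letters $c$ and $C$ denote positive absolute constants. In particular they do not depend on $p$, on the data, or on the parameter $R$ introduced below. By $o(1)$ we mean a quantity that tends to zero as $p\to\infty$, for fixed $R$, uniformly with respect to the data.

\section{Main assumptions and statement of the results}
\label{s2}

All functions are real-valued, and by a {\sl classical} solution we mean a solution of class $C^2$. Our main result is the following.

\begin{theorem}\label{main1}
There exists $p_0>1$ with the following property. For every $d\geq8$ there are $u_0,u_1\in C^\infty_c(\R^d)$ and $T_0>0$ such that, for every real $p\geq p_0$, problem \eqref{nlw} has no classical solution in $[0,T_0]\times\R^d$.

In particular, if $p\geq p_0$ is an odd integer, the maximal smooth solution of \eqref{nlw} has a finite lifespan $T_*$, and
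$$
\limsup_{t\to T_*}\|u(t)\|_{L^\infty(\R^d)}=+\infty .
$$
\end{theorem}

The data are explicit. Let $I(r)$ be the mean value of $e^{r\vartheta_1}$ over $\vartheta\in S^3$, and set
$$
\vp(r)=e^{-r}\big(I(r)-1\big),\qquad \kappa=\Big(\sup_{r\geq0}\vp\Big)^{-1}.
$$
The function $I(r)=1+r^2/8+\dots$ is increasing for $r\geq0$, and $y\mapsto I(|y|)$ is smooth and equal to its own Laplacian in $\R^4$. Hence
\begin{equation}\label{defh}
h(t,y,z)=\kappa\,e^t\big(I(|y|)-I(|z|)\big)
\end{equation}
is a free wave in $\R\times\R^8$.

\begin{defin}
A function $G$ is symmetric if it depends on $x$ only through $|y|$ and $|z|$, and $G^*=-G$. Given $R,\eta>0$, we denote by $\cA_\eta$ the set of pairs $(u_0,u_1)$ of symmetric functions on $B_{R+1}\subset\R^8$ such that
$$
\|u_0-h(-R)\|_{H^{14}(B_{R+1})}+\|u_1-h_t(-R)\|_{H^{13}(B_{R+1})}\leq\eta .
$$
\end{defin}

Theorem \ref{main1} follows from the next statement, which also gives the rate and the stability of the singularity.

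\begin{theorem}\label{main2}
There exist $R,\eta>0$ and $p_0>1$ such that the following holds for every $p\geq p_0$ and every $(u_0,u_1)\in\cA_\eta$. There are $T_\infty\in[-\frac12,\frac12]$ and a classical solution $u$ of $\Box u+f(u)=0$ in
$$
\{(t,x)\in\R\times\R^8:\ -R\leq t<T_\infty,\ t+|x|\leq T_\infty\},
$$
with data $(u_0,u_1)$ at time $-R$, such that
\begin{equation}\label{rate}
0<\limsup_{t\to T_\infty}\ (T_\infty-t)^{\frac2{p-1}}\max_{|x|\leq T_\infty-t}|u(t,x)|<+\infty .
\end{equation}
\end{theorem}

\begin{remark}\label{scaling}
The equation is invariant under translations, under $u\mapsto-u$, and under $u\mapsto\lambda^{\frac2{p-1}}u(\lambda t,\lambda x)$. Therefore, for each $p\geq p_0$, blow-up also occurs for data with arbitrarily small energy and support.
\end{remark}

We use the following classical facts, for which we refer to \cite{H,So}.
\begin{itemize}
\item[a)] Two classical solutions with the same data on a ball coincide in the backward cone having that ball as its base. The solution of $\Box w=F$ with zero data vanishes outside the causal future of the support of $F$.
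\item[b)] Let $s>d/2$ be an integer, and let $p>s+1$ or $p$ be an odd integer. Then $\Box u+f(u)=0$ is locally well posed in $H^s(\R^d)\times H^{s-1}(\R^d)$. The existence time is bounded from below in terms of the norm of the data, and the solution can be continued as long as it stays bounded. The same holds for $\Box w+a\,f(v+w)=0$, if $v$ is smooth and $a\in C^\infty_c(\R\times\R^d)$.
\end{itemize}
By extending the data from a ball to $\R^d$, a) and b) give a unique solution in a truncated backward cone. It can be continued as long as its $H^s\times H^{s-1}$ norm on the sections of the cone stays bounded. By uniqueness, symmetric data give symmetric solutions. From now on $d=8$ and $p>30$.

\section{Estimates from above and from below}
\label{s3}

We first locate the set where $|h|$ touches the level $1$.

\begin{lemma}\label{profile}
The function $\vp$ has a unique maximum point $r_0>0$, and $\vp''(r_0)<0$. In $K_0$ we have $|h(t,x)|\leq\kappa\vp(-t)\leq1$, and $|h|=1$ exactly on $\Sigma\cup\Sigma^*$, where
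$$
\Sigma=\{t=-r_0,\ |y|=r_0,\ z=0\}.
$$
Moreover $\vp(r)\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
We have $\vp'=e^{-r}(1-J)$, where $J=I-I'$ is the mean value of $(1-\vartheta_1)e^{r\vartheta_1}$. The function $J$ is strictly convex and tends to $+\infty$, with $J(0)=1$ and $J'(0)=-\frac14$. So $J=1$ has exactly one positive root $r_0$, and $J'(r_0)>0$. This proves the first statement.

Next, $|I(|y|)-I(|z|)|\leq I(|x|)-1$, with equality only if $y=0$ or $z=0$. Since $|x|\leq-t$ in $K_0$, the second statement follows. The last one is a consequence of dominated convergence.
\end{proof}

The function
$$
g_0(r,z)=\log h(-r,re_1,z)=\log\big(\kappa\vp(r)-\kappa e^{-r}(I(|z|)-1)\big)
$$
vanishes at $(r_0,0)$ together with its gradient, and its Hessian there is negative definite. For $\theta\in(0,r_0/20)$ let
\begin{align*}
\cN&=\{|t+r_0|\leq4\theta,\ ||y|-r_0|\leq2\theta,\ |z|\leq2\theta\},\\
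\cN_0&=\{|t+r_0|<\theta,\ ||y|-r_0|<\theta,\ |z|<\theta\}.
\end{align*}
We fix $\theta$ and $c_1>0$ so small that $\frac34\leq h\leq\frac54$ in $\cN$, and that the Hessian of $g_0$ is at most $-4c_1$ for $|r-r_0|\leq2\theta$, $|z|\leq2\theta$. We also fix a smooth function $\psi$ of $(t,|y|,|z|)$, with $0\leq\psi\leq1$, supported in $\cN$ and equal to $1$ in $\cN_0$.

The spatial distance between $\cN$ and $\cN^*$ is larger than $8\theta$, so neither set meets the causal future of the other. By Lemma \ref{profile} and compactness, there are $c_0>0$ and $0<\delta\leq\min\{\theta/4,1/4\}$ such that
\begin{equation}\label{gap}
|h|\leq1-4c_0\qquad\text{in }K_\delta\setminus(\cN_0\cup\cN_0^*).
\end{equation}

In what follows $R\geq2r_0+2$, and $\varepsilon\in(0,c_0)$ is an absolute constant, fixed by Lemma \ref{contact}.

\begin{defin}\label{adm}
A smooth symmetric free wave $v$ on $[-R,1]\times\R^8$ is admissible if $\|v-h\|_{C^2([-R,1]\times\R^8)}\leq\varepsilon$ and
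$$
|\nabla^j(v-h)|+|\nabla^j(v-h)_t|\leq\varepsilon\,p^{(j-2)^+/2},\qquad0\leq j\leq20 .
$$
\end{defin}

\begin{lemma}\label{contact}
If $\varepsilon$ is small enough, every admissible $v$ satisfies
\begin{equation}\label{vt}
\tfrac12\leq v\leq2,\qquad\tfrac34\leq\frac{v_t}{v}\leq\tfrac54\qquad\text{in }\cN .
\end{equation}
Moreover there are $T$ and $r_1$, with $|T|\leq\delta/2$ and $|r_1-r_0|\leq\theta/4$, such that, setting $q(x)=(|y|-r_1)^2+|z|^2$,
\begin{equation}\label{logv}
-Cq(x)\leq\log v(T-|y|,x)\leq-c_1q(x)\qquad\text{if }||y|-r_0|\leq2\theta,\ |z|\leq2\theta .
\end{equation}
\end{lemma}

\begin{proof}
Since $h_t=h$, \eqref{vt} is clear. For $|T|\leq\delta$ consider $\log v(T-r,re_1,z)$ on the convex set $\{|r-r_0|\leq2\theta,\ |z|\leq2\theta\}$. This function differs from $T+g_0$ by $O(\varepsilon)$ in $C^2$, so its Hessian lies between $-C$ and $-2c_1$. Its maximum is continuous in $T$ and equals $T+O(\varepsilon)$, hence it vanishes for some $T=O(\varepsilon)$.

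The maximum point is unique and lies within $O(\sqrt\varepsilon)$ of $(r_0,0)$. By rotation invariance in $z$ it has the form $(r_1,0)$. Now \eqref{logv} is Taylor's formula.
\end{proof}

Given an admissible $v$, we define
\begin{gather*}
\sigma=t+|y|-T,\qquad t_0=T-r_1,\qquad\Lambda=p\,\frac{v_t}{v}(t_0,r_1e_1,0)\in\big[\tfrac34p,\tfrac54p\big],\\
\Phi(x)=(\psi\,v^p)(T-|y|,x).
\end{gather*}
Thus $\Phi$ is the nonlinear term restricted to the null hypersurface $\{\sigma=0\}$. By \eqref{logv},
\begin{equation}\label{Phi}
0\leq\Phi\leq e^{-c_1pq}\ \text{ in }\R^8,\qquad\Phi\geq e^{-Cpq}\ \text{ if }\sqrt q\leq\theta/4 .
\end{equation}

Let $\mathcal K_\Lambda$ be the fundamental solution of $\Lambda^2-\Delta$ in $\R^8$ that decays at infinity. From the asymptotics of the modified Bessel function of order $3$, there is an absolute constant $c_*>0$ such that
\begin{equation}\label{yuk}
\mathcal K_\Lambda(x)=c_*\,\Lambda^{5/2}\,|x|^{-7/2}e^{-\Lambda|x|}\Big(1+O\Big(\frac1{\Lambda|x|}\Big)\Big)\qquad\text{if }\Lambda|x|\geq1 .
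\end{equation}
The amplitude of the emitted wave will be given by
$$
A(\zeta)=c_*\Lambda^{5/2}\int_{\R^8}|y|^{-7/2}\exp\Big(-\frac{|\sqrt\Lambda\,z-\zeta|^2}{2|y|}\Big)\,\Phi(y,z)\,dy\,dz,\qquad\zeta\in\R^4 .
$$

\begin{lemma}\label{amp}
For large $p$ we have $c\leq A(0)\leq C$ and $\|A\|_{C^{15}(\R^4)}\leq C$.
\end{lemma}

\begin{proof}
The sphere $\{q=0\}$ has codimension $5$, and $|y|$ is comparable to $1$ on the support of $\Phi$. By \eqref{Phi}, $\int\Phi\leq Cp^{-5/2}$, which gives the bounds from above. On the set $\{q\leq1/p\}$, whose measure is at least $cp^{-5/2}$, the integrand defining $A(0)$ is bounded from below by a positive constant.
\end{proof}

We can now define
\begin{equation}\label{tau}
\tau=\log\frac{\kappa}{A(0)} .
\end{equation}
By Lemma \ref{amp}, $|\tau|\leq\tau_0$ for an absolute constant $\tau_0$. We put $L=2(\tau_0+1)$, so that
\begin{equation}\label{L}
\frac{\tau+1}{\Lambda}\leq\frac Lp .
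\end{equation}
Finally we introduce the weights
$$
\rho=e^{-p\sigma/2},\qquad E=e^{-\frac23p|\sigma|-\frac12c_1pq},\qquad\omega(t)=e^{-c_2\sqrt p\,|t-t_0|},
$$
where $c_2=\min\{1/12,c_1/4\}$.

\begin{lemma}\label{env}
In $\cN\cap\{p\sigma\leq2L\}$ we have
\begin{gather}
v^p\leq Ce^{-\frac34p|\sigma|-c_1pq},\qquad v^p\,(1+\sqrt p\,|z|)^{20}\leq CE,\label{vp}\\
|pD^\alpha v|\leq C(1+\sqrt p\,|z|),\qquad1\leq|\alpha|\leq20 .\label{Dv}
\end{gather}
Moreover, for every $t\in\R$,
\begin{equation}\label{Eint}
E(t,\cdot)\leq C\omega(t),\qquad p^3\|\rho E(t,\cdot)\|_{L^2(\{|y|\leq2r_0\})}\leq Cp^{3/2}\omega(t).
\end{equation}
\end{lemma}

\begin{proof}
We integrate $v_t/v$ in time from $T-|y|$ to $t$. By \eqref{vt} and \eqref{logv} we get $\log v\leq-\frac34|\sigma|+4L/p-c_1q$, and \eqref{vp} follows since $|z|^2\leq q$.

For $|\alpha|=1$, \eqref{Dv} holds because $|\nabla_yv|\leq C$ and, by rotation invariance, $|\nabla_zv|\leq C|z|$. For $|\alpha|=j\geq2$, Definition \ref{adm} gives $|pD^\alpha v|\leq p^{1-j/2}|\nabla^jv|\leq C$.

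Since $t-t_0=\sigma-(|y|-r_1)$, we have $\sqrt p\,|t-t_0|\leq p|\sigma|+pq+1$. Therefore
$$
\max\{E,\rho E\}\leq e^{-\frac16p|\sigma|-\frac12c_1pq}\leq C\omega(t)\,e^{-\frac1{12}p|\sigma|-\frac14c_1p|z|^2}.
$$
The square of the last exponential has integral at most $Cp^{-1}p^{-2}$ over $\{|y|\leq2r_0\}$. This proves \eqref{Eint}.
\end{proof}

\section{The wave emitted by the contact set}
\label{s4}

Let $v$ be admissible, and let $\chi$ be a fixed smooth function with $0\leq\chi\leq1$, $\chi=1$ on $(-\infty,L]$ and $\chi=0$ on $[2L,\infty)$. In this section we study the problem
\begin{equation}\label{beam}
\begin{cases}
\Box w=-F,\qquad F=\psi\,\chi(p\sigma)\,f(v+w),\\
w=0\quad\mbox{for $t\leq-R$.}
\end{cases}
\end{equation}
The source varies on the scale $p^{-1}$ in $|y|$ and on the scale $p^{-1/2}$ in $z$. Accordingly, at a given time $t$ we set
$$
\|G\|_k=p^3\sum_{|\alpha|\leq k}\|\rho\,D^\alpha G\|_{L^2(\R^8)} .
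$$
This is a weighted $H^k$ norm in the variables $(py,\sqrt p\,z)$. We need two linear lemmas.

\begin{lemma}\label{energy}
Let $(w,w_t)\in C((-\infty,1];H^1\times L^2)$ solve $\Box w=G$, with $G\in C((-\infty,1];L^2)$, and suppose that $e^{-pt/2}\|(w,w_t)(t)\|_{H^1\times L^2}\to0$ as $t\to-\infty$. Let $\tilde\rho$ be either $\rho$, or $\rho$ multiplied by the characteristic function of $\{p\sigma\leq L\}$. Then
$$
\|(\tilde\rho w)(t)\|_{L^2}+\frac1p\|(\tilde\rho w_t)(t)\|_{L^2}\leq\frac3p\int_{-\infty}^t\|(\tilde\rho G)(t')\|_{L^2}\,dt' .
$$
\end{lemma}

\begin{proof}
Let $b\geq0$ be a nonincreasing, locally Lipschitz function and $\mathsf e=\frac12(w_t^2+|\nabla w|^2)$. Since $\sigma_t=1=|\nabla\sigma|$,
$$
\frac d{dt}\int b(\sigma)\,\mathsf e=\int b'(\sigma)\big(\mathsf e-w_t\nabla w\cdot\nabla\sigma\big)+\int b(\sigma)Gw_t\leq\int b(\sigma)Gw_t .
$$
We take $b(\sigma)=\tilde\rho^2$, by approximation in the second case, and we recall that $\tilde\rho\leq e^{-p(t-T)/2}$. This gives $\|\tilde\rho w_t\|_{L^2}\leq\int_{-\infty}^t\|\tilde\rho G\|_{L^2}$.

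To estimate $w$ we write $w(t)=\int_{-\infty}^tw_t$ and use that $\tilde\rho(t,x)\leq e^{-p(t-t')/2}\tilde\rho(t',x)$ for $t'\leq t$.
\end{proof}

\begin{lemma}\label{sob}
If $G$ is invariant under rotations of $y$ and $|\alpha|\leq15$, then
$$
|D^\alpha G|\leq C(1+p|y|)^{-3/2}\,e^{p\sigma/2}\,\|G\|_{20} .
$$
\end{lemma}

\begin{proof}
We use the variables $(\xi,\zeta)=(py,\sqrt p\,z)$, in which $\rho$ varies by a bounded factor on unit balls. Let $S=\sum_{j\leq20}|\nabla_{\xi,\zeta}^jG|^2$. Since $H^5$ embeds in $L^\infty$ in dimension $8$, the value of $\rho^2|D^\alpha G|^2$ at a point is at most $C$ times the integral of $\rho^2S$ over the unit ball centered there.

The function $\rho^2S$ is invariant under rotations of $\xi\in\R^4$, and this ball has at least $c(1+|\xi|)^3$ pairwise disjoint rotated copies. Summing over them gives the result.
\end{proof}

\begin{prop}\label{exist}
For large $p$, problem \eqref{beam} has a solution for $t\leq1$. It is invariant under rotations of $y$ and of $z$, it vanishes in $\cN^*$, and
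\begin{equation}\label{wbound}
|D^\alpha w|+\frac1p|D^\alpha w_t|\leq C(1+p|y|)^{-3/2}e^{p\sigma/2},\qquad|\alpha|\leq15 .
\end{equation}
\end{prop}

\begin{proof}
Let $w$ be the local solution in $H^{21}\times H^{20}$. The invariance follows from uniqueness, and $w=0$ in $\cN^*$ by finite speed of propagation.

Assume that $\|w\|_{20}\leq p^{1/4}$ up to a certain time. On the support of $\psi\chi(p\sigma)$ we have $|y|\geq r_0/2$ and $p\sigma\leq2L$. There, by Lemma \ref{sob},
$$
|pD^\alpha w|\leq Cp^{-1/4},\qquad|\alpha|\leq15 .
$$
In particular $v+w\geq\frac14$ and $(v+w)^p\leq Cv^p$, so that
$$
|f^{(j)}(v+w)|\leq Cp^jv^p,\qquad j\leq20 .
$$
The scaled derivatives of $\psi\chi(p\sigma)$ are bounded. By the chain rule, for $|\alpha|\leq20$ the function $|D^\alpha F|$ is bounded by a finite sum of terms
$$
Cv^p\prod_{i=1}^j|pD^{\alpha_i}(v+w)|,\qquad j\geq0,\quad|\alpha_i|\geq1,\quad\sum_i|\alpha_i|\leq20 .
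$$
At most one $\alpha_i$ has length larger than $15$. Using \eqref{vp} and \eqref{Dv} we obtain
$$
|D^\alpha F|\leq CE\Big(1+\sum_{|\beta|\leq20}|pD^\beta w|\Big).
$$
Since $F$ vanishes for $|y|>2r_0$, \eqref{Eint} gives
$$
\|F\|_{20}\leq C\omega(t)\big(p^{3/2}+p\|w\|_{20}\big)\leq Cp^{3/2}\omega(t).
$$
We apply Lemma \ref{energy} to each $D^\alpha w$. As $\int_\R\omega\leq Cp^{-1/2}$, we find
$$
\|w\|_{20}+\frac1p\|w_t\|_{20}\leq\frac Cp\,p^{3/2}\,p^{-1/2}=C .
$$
For large $p$ this improves our assumption. By continuity the bound holds as long as the solution exists, so the solution exists up to $t=1$. Finally \eqref{wbound} follows from Lemma \ref{sob}.
\end{proof}

We now pass to the limit near the vertex. Set
\begin{equation}\label{times}
T'=T+\frac\tau\Lambda,\qquad t_1=T'-\frac R\Lambda .
\end{equation}

\begin{prop}\label{limit}
In $C^{14}(\overline B_{R+1})$ we have
$$
w\Big(t_1,\frac x\Lambda\Big)=-\kappa e^{-R}I(|y|)+o(1),\qquad\frac1\Lambda\,w_t\Big(t_1,\frac x\Lambda\Big)=-\kappa e^{-R}I(|y|)+o(1).
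$$
\end{prop}

\begin{proof}
We compare $w$ with the explicit function
$$
W(t,x)=-e^{\Lambda(t-T)}\big(\mathcal K_\Lambda*(e^{\Lambda|y|}\Phi)\big)(x),
$$
which satisfies $\Box W=-e^{\Lambda\sigma}\Phi$ and $W_t=\Lambda W$.

\smallskip
{\sl Step 1: the two sources are close.} We claim that
\begin{equation}\label{close}
|F-e^{\Lambda\sigma}\Phi|\leq o(1)\,E\qquad\text{in }\{p\sigma\leq L\}.
\end{equation}
By \eqref{Phi}, \eqref{vp} and \eqref{wbound}, both terms are bounded in this region by $Ce^{-\frac34p|\sigma|-c_1pq}$. This is $o(1)E$ if $|\sigma|\geq p^{-2/3}$ or $\sqrt q\geq p^{-2/5}$.

At the remaining points $\psi=1$, both at $(t,x)$ and at $(T-|y|,x)$. On the segment joining these two points we have $v_t/v=\Lambda/p+O(|\sigma|+\sqrt q)$. Hence
$$
p\log v(t,x)=\log\Phi(x)+\Lambda\sigma+O(p^{-1/15}).
$$
Moreover $(1+w/v)^p=1+O(p^{-1/2})$ by \eqref{wbound}. This proves \eqref{close}.

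Both sources vanish for $|y|>2r_0$. Since $\Lambda>p/2$, we may apply Lemma \ref{energy} to $w-W$, with the truncated weight. By \eqref{close} and \eqref{Eint},
\begin{equation}\label{diff}
p^3\|\tilde\rho\,(w-W)(t_1)\|_{L^2}+p^2\|\tilde\rho\,(w-W)_t(t_1)\|_{L^2}=o(1).
\end{equation}

\smallskip
{\sl Step 2: the limit of $W$.} Let $x=(\xi/\Lambda,\zeta/\sqrt\Lambda)$, with $(\xi,\zeta)$ in
$$
Q=\{|\xi|\leq R+1,\ |\zeta|\leq1\},
$$
and let $x'=(y',z')$ be in the support of $\Phi$. In all cases $\Lambda|x-x'|\geq\Lambda|y'|-|\xi|$. So, by \eqref{Phi} and \eqref{yuk}, the points with $|z'|>p^{-1/3}$ contribute $o(1)$ to the convolution. If $|z'|\leq p^{-1/3}$, then $|x-x'|=|y'|+o(1)$ and
$$
\Lambda|x-x'|=\Lambda|y'|-\xi\cdot\frac{y'}{|y'|}+\frac{|\sqrt\Lambda\,z'-\zeta|^2}{2|y'|}+o(1).
$$
We insert this in \eqref{yuk}, recalling that $\Lambda^{5/2}\int\Phi\leq C$. Since $\Phi$ is radial in $y'$, the factor $e^{\xi\cdot y'/|y'|}$ averages to $I(|\xi|)$. As $\Lambda(t_1-T)=\tau-R$, we obtain
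\begin{equation}\label{Wlim}
W\Big(t_1,\frac\xi\Lambda,\frac\zeta{\sqrt\Lambda}\Big)=-e^{\tau-R}I(|\xi|)A(\zeta)+o(1)\qquad\text{uniformly in }Q .
\end{equation}

\smallskip
{\sl Step 3: conclusion.} At time $t_1$ the points corresponding to $Q$ satisfy $p\sigma\leq L$, by \eqref{L}. Thus $\tilde\rho\geq e^{-L/2}$ there. We also have $d\xi\,d\zeta=\Lambda^6dx$. By \eqref{diff} and \eqref{Wlim}, the function
$$
w\Big(t_1,\frac\xi\Lambda,\frac\zeta{\sqrt\Lambda}\Big)+e^{\tau-R}I(|\xi|)A(\zeta)
$$
is $o(1)$ in $L^2(Q)$. By \eqref{wbound} and Lemma \ref{amp} it is bounded in $C^{15}(Q)$, so by interpolation it is $o(1)$ in $C^{14}(Q)$. The same holds with $w_t/\Lambda$ in place of $w$, because $W_t=\Lambda W$.

We finally take $\xi=y$ and $\zeta=z/\sqrt\Lambda$, with $(y,z)\in\overline B_{R+1}$. Then $A(z/\sqrt\Lambda)=A(0)+o(1)$ in $C^{14}$, and $e^\tau A(0)=\kappa$ by \eqref{tau}.
\end{proof}

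\section{From one scale to the next}
\label{s5}

We can now prove that the set of data $\cA_\eta$ reproduces itself.

\begin{prop}\label{step}
There exist $R\geq2r_0+2$ and $\eta_0>0$ such that the following holds for large $p$. For every $(u_0,u_1)\in\cA_{\eta_0}$ there are $T'$ and $\Lambda\in[\frac34p,\frac54p]$, with $|T'|+1/\Lambda\leq\frac14$, such that:
\begin{itemize}
\item[i)] the solution $u$ of $\Box u+f(u)=0$ with data $(u_0,u_1)$ at time $-R$ exists in
$$
\cD=\Big\{-R\leq t\leq T'-\frac R\Lambda,\ \ t+|x|\leq T'+\frac1\Lambda\Big\},
$$
and $|u|\leq3$ in $\cD$;
\item[ii)] the data at time $-R$ of the solution
$$
\tilde u(t,x)=-\Lambda^{-\frac2{p-1}}\,u\Big(T'+\frac t\Lambda,\frac x\Lambda\Big)
$$
belong to $\cA_{\eta(p)}$, where $\eta(p)\to0$ as $p\to\infty$ and $\eta(p)$ does not depend on $(u_0,u_1)$.
\end{itemize}
\end{prop}

\begin{proof}
{\sl Step 1: regularization of the data.} We extend $(u_0-h(-R),u_1-h_t(-R))$ to $\R^8$ by a bounded extension operator. We then make the extension symmetric by averaging over the rotations of $y$ and $z$ and taking the odd part under their exchange. Let $g$ be the free wave with these data at time $-R$. On $[-R,1]$ the norm of $(g,g_t)$ in $H^{14}\times H^{13}$ is at most $C_R\,\eta_0$.

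Let $g^\flat$ be obtained from $g$ by removing the space frequencies of modulus larger than $\sqrt p$, and set $v=h+g^\flat$. By the Sobolev embedding, $v$ is admissible if $\eta_0$ is small in terms of $R$. Moreover, for $|\alpha|\leq13$,
\begin{equation}\label{rough}
\|\partial^\alpha(g-g^\flat)\|_{L^2}+\|\partial^\alpha\nabla_{t,x}(g-g^\flat)\|_{L^2}\leq C_R\,p^{(|\alpha|-13)/2}.
\end{equation}
Let $\Lambda$, $T'$, $t_1$ and $w$ be associated with $v$ as in Sections \ref{s3} and \ref{s4}. For large $p$ we have $|T'|+1/\Lambda\leq\delta$. Hence $\cD\subset K_\delta$, and the base of $\cD$ lies in $B_{R+1}$.

\smallskip
{\sl Step 2: the approximate solution and the choice of $R$.} Let
$$
U=v+w-w^* .
$$
By \eqref{L}, in $\cD$ we have $p\sigma\leq L$ and $p\sigma^*\leq L$, so the cut-off $\chi$ is equal to $1$. Recall that $w^*=0$ in $\cN$, that $w=0$ in $\cN^*$, that $v^*=-v$ and that $f$ is odd. It follows that
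\begin{equation}\label{eqU}
\Box U=-(\psi+\psi^*)f(U)\qquad\text{in }\cD .
\end{equation}

If $R\geq4\tau_0$, in $\cD$ we also have $p\sigma\leq p|y|+p(\tau-R)/\Lambda\leq p|y|-R/2$. We use \eqref{wbound}, distinguishing the cases $p|y|\leq R/4$ and $p|y|>R/4$, and find
$$
|w|\leq C\big(e^{-R/8}+R^{-3/2}\big)\qquad\text{in }\cD,
$$
where $C$ does not depend on $R$. We fix $R$ so large that the right hand side is at most $c_0/2$, and then we fix $\eta_0$ as in Step 1. From now on the constants may depend on $R$.

By \eqref{gap}, Definition \ref{adm} and \eqref{wbound}, in $\cD\setminus(\cN_0\cup\cN_0^*)$ we have
\begin{equation}\label{far}
|U|\leq1-2c_0,\qquad p^{-|\alpha|}|\partial^\alpha U|\leq C\quad\text{for }|\alpha|\leq13 .
\end{equation}
In $\cD\cap(\cN\cup\cN^*)$ the emitted wave and its scaled derivatives are $O(p^{-3/2})$. So, by \eqref{vt} and Lemma \ref{env}, in that set
\begin{equation}\label{near}
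\tfrac13\leq|U|\leq\tfrac52,\qquad|U|^p\leq C\omega(t),\qquad p^{-|\alpha|}|\partial^\alpha U|\leq\frac Cp\quad\text{for }1\leq|\alpha|\leq13 .
\end{equation}

\smallskip
{\sl Step 3: the error.} As long as $u$ exists, the function $e=u-U$ satisfies, by \eqref{eqU},
$$
\Box e=-\big(f(U+e)-f(U)\big)-(1-\psi-\psi^*)f(U).
$$
Let $\cD_t$ be the section of $\cD$ at time $t$, which is a ball of radius at least $1/p$. Define
$$
|G|_t=\sum_{|\alpha|\leq13}p^{-|\alpha|}\|\partial^\alpha G(t)\|_{L^2(\cD_t)},\qquad\cY(t)=|e|_t,\qquad\cZ(t)=|\nabla_{t,x}e|_t .
$$
At time $-R$ the data of $e$ are those of $g-g^\flat$. So \eqref{rough} gives
$$
\cY(-R)+\cZ(-R)\leq Cp^{-13/2}.
$$
Assume that $\cY\leq p^{-5}$ up to a certain time. The Sobolev inequality on balls of radius $1/p$ gives
\begin{equation}\label{esup}
p^{-|\alpha|}|\partial^\alpha e|\leq Cp^4\cY\leq\frac Cp,\qquad|\alpha|\leq8 .
\end{equation}

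We write $f(U+e)-f(U)=\int_0^1f'(U+\mu e)\,e\,d\mu$ and apply $p^{-|\alpha|}\partial^\alpha$, with $|\alpha|\leq13$. The integrand becomes a finite sum of terms. Each of them is a bounded multiple of $f^{(j+1)}(U+\mu e)$ times $j+1$ factors, and each factor is of one of two kinds:
\begin{itemize}
\item $p^{-|\beta|}\partial^\beta U$, with $|\beta|\geq1$;
\item $p^{-|\beta|}\partial^\beta e$, with $|\beta|\geq0$.
\end{itemize}
At least one factor is of the second kind. We estimate in $L^2$ a factor of the second kind of highest order. The other factors of that kind have order at most $6$, so they obey \eqref{esup}.

In $\cN\cup\cN^*$, by \eqref{near} and \eqref{esup}, we have $|f^{(j+1)}(U+\mu e)|\leq Cp^{j+1}\omega(t)$, and each of the remaining $j$ factors is at most $C/p$. In the rest of $\cD$ we have $|U+\mu e|\leq1-c_0$, by \eqref{far}. There $f^{(j+1)}(U+\mu e)$ is exponentially small in $p$, and the remaining factors are bounded. By \eqref{far} again, $|(1-\psi-\psi^*)f(U)|_t$ is exponentially small as well. Hence, for large $p$,
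$$
|\Box e|_t\leq V(t)\,\cY(t)+p^{-7},\qquad V(t)=Cp\,\omega(t)+\frac1p .
$$

The sections $\cD_t$ shrink with unit speed, so the energy inequality gives
\begin{equation}\label{YZ}
\cZ(t)\leq Cp^{-13/2}+\int_{-R}^tV\cY,\qquad\cY(t)\leq Cp^{-13/2}+\int_{-R}^t\cZ .
\end{equation}
Therefore
$$
\cY(t)\leq Cp^{-13/2}+\int_{-R}^t(t-t')V(t')\,\cY(t')\,dt' .
$$
Let $b(t)=1+\sqrt p\,|t-t_0|$. Since $t-t'\leq p^{-1/2}b(t)b(t')$,
$$
\frac{\cY(t)}{b(t)}\leq Cp^{-13/2}+\int_{-R}^tp^{-1/2}b^2V\,\frac\cY b,\qquad\text{with}\qquad\int_{-R}^1p^{-1/2}b^2V\leq C .
$$
By Gronwall's lemma, $\cY\leq Cp^{-13/2}b$. Now $b\leq C\sqrt p$ on $[-R,1]$ and $\int_{-R}^1bV\leq C\sqrt p$, so \eqref{YZ} yields
\begin{equation}\label{final}
\cY+\cZ\leq Cp^{-6}.
\end{equation}
For large $p$ this improves our assumption on $\cY$. It also bounds the $H^{14}\times H^{13}$ norm of $(u,u_t)$ on $\cD_t$. Hence $u$ exists in all of $\cD$ and \eqref{final} holds up to $t_1$. By \eqref{far}, \eqref{near} and \eqref{esup}, $|u|\leq3$. This proves i).

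\smallskip
{\sl Step 4: the new data.} The top of $\cD$ is the ball of radius $(R+1)/\Lambda$ at time $t_1$. For a function $G$, consider the pair
$$
\mathcal P(G)=\Big(G\big(t_1,\tfrac\cdot\Lambda\big),\ \tfrac1\Lambda G_t\big(t_1,\tfrac\cdot\Lambda\big)\Big)\in H^{14}(B_{R+1})\times H^{13}(B_{R+1}).
$$
We estimate it for the three parts of $u=v+(w-w^*)+e$.

By \eqref{final}, the norm of $\mathcal P(e)$ is at most $Cp^4(\cY+\cZ)\leq Cp^{-2}$.

Since $v$ is symmetric, $v(t_1,0)=0$. Together with Definition \ref{adm}, this gives $\mathcal P(v)=O(1/p)$.

By Proposition \ref{limit} and \eqref{defh},
$$
\mathcal P(w-w^*)=-\big(h(-R),h_t(-R)\big)+o(1).
$$
The data of $\tilde u$ at time $-R$ are $-\Lambda^{-\frac2{p-1}}\mathcal P(u)$. They are symmetric, and $\Lambda^{-\frac2{p-1}}=1+o(1)$. This proves ii).
\end{proof}

\section{Proofs of Theorems \ref{main1} and \ref{main2}}
\label{s6}

\begin{proof}[Proof of Theorem \ref{main2}]
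Let $R$ and $\eta_0$ be given by Proposition \ref{step}, and let $x_0=(r_0e_1,0)$. We have $|x_0|\leq R-1$ and $h(-R,x_0)=e^{r_0-R}$. We choose $\eta\leq\eta_0$ so small that
\begin{equation}\label{low}
u_0(x_0)\geq\tfrac12e^{r_0-R}\qquad\text{for every }(u_0,u_1)\in\cA_\eta .
\end{equation}
Then we choose $p_0$ so that, for $p\geq p_0$, Proposition \ref{step} holds with $\eta(p)\leq\eta$.

Fix $p\geq p_0$ and $(u_0,u_1)\in\cA_\eta$. The proposition can be applied infinitely many times. Let $T'_n$ and $\Lambda_n$, for $n\geq0$, be the numbers obtained at each step. Define $S_0=0$, $\ell_0=1$ and
$$
S_{n+1}=S_n+\ell_nT'_n,\qquad\ell_{n+1}=\frac{\ell_n}{\Lambda_n},\qquad s_n=S_n-R\ell_n .
$$
Undoing the scalings, we obtain a solution $u$ in each of the sets
$$
\cD^{(n)}=\{s_n\leq t\leq s_{n+1},\ t+|x|\leq S_{n+1}+\ell_{n+1}\}.
$$
It satisfies $|u|\leq3\ell_n^{-\frac2{p-1}}$ in $\cD^{(n)}$, and the data at time $-R$ of
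$$
(-1)^n\ell_n^{\frac2{p-1}}\,u(S_n+\ell_nt,\ell_nx)
$$
belong to $\cA_\eta$. The base of $\cD^{(n+1)}$ is contained in the top of $\cD^{(n)}$, and the Cauchy data agree there. So the pieces form a single classical solution.

Since $|T_n'|\leq\frac14$ and $\Lambda_n\geq2$, the sequence $S_n$ converges to a limit $T_\infty$, with $|T_\infty-S_n|\leq\ell_n/2$. In particular $|T_\infty|\leq\frac12$, and the union of the sets $\cD^{(n)}$ contains $K_{T_\infty}\cap\{-R\leq t<T_\infty\}$. Moreover
$$
(R-1)\ell_n\leq T_\infty-s_n\leq(R+1)\ell_n .
$$
The bound on $|u|$ in $\cD^{(n)}$ now gives the inequality on the right in \eqref{rate}.

The points $(s_n,\ell_nx_0)$ belong to $K_{T_\infty}$ and, by \eqref{low},
\begin{equation}\label{blow}
|u(s_n,\ell_nx_0)|\geq\tfrac12e^{r_0-R}\,\ell_n^{-\frac2{p-1}}\longrightarrow+\infty .
\end{equation}
This gives the inequality on the left.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
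Let $R$ and $p_0$ be as in Theorem \ref{main2}. We write the points of $\R^d$ as $(x,\bar x)\in\R^8\times\R^{d-8}$. Let $\Xi\in C^\infty_c(\R^d)$ be equal to $1$ in the ball of radius $R+1$, and set
$$
u_0(x,\bar x)=u_1(x,\bar x)=\Xi(x,\bar x)\,h(-R,x),\qquad T_0=R+1 .
$$
Let $p\geq p_0$, and let $u$ be the solution given by Theorem \ref{main2} for the data $(h(-R),h_t(-R))$. As a function of $(t,x,\bar x)$, $u(t-R,x)$ is a classical solution in the cone
$$
\{0\leq t<T_\infty+R,\ \ t+|(x,\bar x)|\leq T_\infty+R\}.
$$
Since $h_t=h$, its data on the base of this cone are $(u_0,u_1)$.

A classical solution of \eqref{nlw} in $[0,T_0]\times\R^d$ would coincide with it in the cone, by property a) of Section \ref{s2}. It would also be bounded on the closure of the cone, which is compact. This contradicts \eqref{blow}. The last statement of the theorem follows from property b).
\end{proof}

\section{Open problems}
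\label{s7}

Our argument says nothing about the dimensions $3\leq d\leq7$, and it gives no explicit value of $p_0$. In these two respects the results of \cite{SWZ,BC} for complex-valued solutions are stronger.

The restriction on the dimension comes from Proposition \ref{exist}. If the construction is formally repeated in $\R^m\times\R^m$, the emitted wave has size $p^{-(m-1)/2}$ on the contact set. We need this to be much smaller than $1/p$, that is $m\geq4$. For $m=3$ the emitted wave changes its own source by a factor of order one. This interaction should be described by the Liouville equation, as in \cite{T1}, and we expect the cascade to survive.

\begin{conj}
Theorem \ref{main1} holds also for $d=6$ and $d=7$.
\end{conj}

The symmetry is used in an essential way. It keeps the contact set three-dimensional, and it makes every wave of the cascade vanish at the origin, where the next one is formed. A perturbation without symmetry may reduce the contact set to a single point, and then the gain due to focusing is lost. We do not know whether an open set of real data, with no symmetry, can lead to blow-up. We also do not know whether a real radial solution can blow up.

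\end{document}
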